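\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}\newcommand{\G}{\mathcal G}\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}\newcommand{\PP}{\mathbb P}\newcommand{\EE}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\proj}{\operatorname{proj}}\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Buffon's needle in a prescribed direction]{Buffon's needle dropped in a prescribed direction on self-similar sets of dimension greater than one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G$ be a planar self-similar set of dimension greater than one. Suppose that the maps generating $\G$ have algebraic coefficients and that one of them rotates by an irrational multiple of $\pi$. We prove that the projection of $\G$ has positive length in every direction of algebraic slope. If the fixed points of the maps do not lie in a similar copy of the field generated by the linear parts, then the projection has positive length in every direction. No separation or homogeneity is assumed, and the dimension may be arbitrarily close to one. The proof builds a measure adapted to the direction. Its main tool is a logarithmic Sobolev inequality for digit expansions, which we derive from Baker's theorem.
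\end{abstract}
\maketitle

\section{\bf Introduction}

Write $\proj_\theta$ for the orthogonal projection of $\C$ onto the line at angle $\theta$ to the real axis. Drop a long needle at random, perpendicularly to this line. The chance that it meets a bounded set $E$ is proportional to the length $|\proj_\theta E|$. The average over $\theta$ is the \textbf{Favard length}, or \textbf{Buffon needle probability}, of $E$.

Place $L$ disjoint discs of radius $1/L$ in the unit disc and iterate. Unless the limit set lies on a line, Besicovitch's theorem says that almost all its projections are null. Nazarov, Peres and Volberg \cite{NPV} and Bond and Volberg \cite{BV} estimated how fast the Favard length of the $n$-th generation decays. For the one-dimensional Sierpinski gasket, Kenyon \cite{Ke} decided for each individual direction whether the needle has a positive chance of hitting the set.

Now make the discs a little larger. By Marstrand's theorem \cite{Ma} almost every projection has positive length, but the theorem does not name a direction. This paper is about individual directions in that situation. Let $\G$ be the attractor of contractions
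\begin{equation}\label{ifs}
S_k(z)=\lambda_kz+b_k,\qquad k=1,\dots,L,
\end{equation}
where $\arg\lambda_k\notin\pi\Q$ for at least one $k$. Assume that $\dim_H\G>1$.

Peres and Shmerkin \cite[Theorem 5]{PS} proved that every projection of such a set has Hausdorff dimension $1$. Shmerkin and Solomyak \cite{SS} proved that the directions of zero length form a set of dimension zero. For separated systems with a common linear part $\lambda$, Rapaport \cite{R2} obtained positive length in all directions when $\lambda$ avoids a set of dimension zero. Neither exceptional set is explicit. Exceptions do occur, at least for the natural measures \cite{R1}.

Explicit conditions were found recently by Algom, Rodriguez Hertz and Wang \cite{ARW} for nonlinear and self-affine systems, and by Jin and Sahlsten \cite{JS} for \eqref{ifs}. The latter need $\dim_H\G>1+2\tau$, where $\tau\ge1/L$ is a simultaneous Diophantine exponent of the angles. For a given $L$ this excludes dimensions near $1$. It also excludes every system with a single angle of rotation.

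Our main result reaches the threshold $1$ for all algebraic systems.

\begin{theorem}\label{main}
Let $\G$ be as above, with all $\lambda_k$ and $b_k$ algebraic. Then $|\proj_\theta\G|>0$ whenever $\tan\theta$ is algebraic or infinite.
\end{theorem}

Section \ref{discussion} gives such a set with a residual set of null directions, so some restriction on $\theta$ is needed. However, null directions require an arithmetic coincidence among the maps.

\begin{theorem}\label{all}
Suppose in addition that three of the maps have distinct fixed points $z_1,z_2,z_3$ with
$$
\frac{z_3-z_2}{z_2-z_1}\notin\Q(\lambda_1,\dots,\lambda_L).
$$
Then $|\proj_\theta\G|>0$ for every $\theta$.
\end{theorem}

On the way we get a bound for all directions. The dimension theorem of \cite{PS} gives only $r^{\e}$ here.

\begin{theorem}\label{quant}
Let $\G$ be as in Theorem \ref{main}. For every $\theta$, every $\e>0$ and all small $r$, the $r$-neighborhood of $\proj_\theta\G$ has length at least $\exp(-(\log\frac1r)^{\e})$.
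\end{theorem}

Several ingredients are borrowed. Setting aside a sparse family of digits to smooth the remaining ones is Shmerkin's idea \cite{Sh}. We count large Fourier coefficients by the Erd\H os--Kahane argument (see \cite{PSS}). Our use of Baker's theorem to find nonzero digits at many scales follows Stewart \cite{St}. The passage from a logarithmic Sobolev inequality to an $L^p$-improving estimate is due to Gross \cite{Gr}; for Cantor measures, estimates of this kind were proved by Christ \cite{Ch}.

\section{\bf The result for a twisted gasket. Sketch of the proof}

Let $\mathcal S_\lambda$ be the attractor of the three maps $\lambda z+e^{2\pi ik/3}$. For $|\lambda|<2\sqrt3-3$ they send the disc of radius $1/(1-|\lambda|)$ about $0$ to three disjoint subdiscs, so $\dim_H\mathcal S_\lambda=\log3/\log(1/|\lambda|)$. The ratio in Theorem \ref{all} is $e^{2\pi i/3}\notin\Q(i)$.

\begin{cor}
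Let $\lambda\in\Q(i)$, $\arg\lambda\notin\pi\Q$ and $\frac13<|\lambda|<2\sqrt3-3$. Then every projection of $\mathcal S_\lambda$ has positive length.
\end{cor}

Examples are $\lambda=1/(2+i)$ and $\lambda=(3+4i)/14$. For $\lambda=(3+4i)/15$, of modulus $\frac13$, almost every projection is null.

\subsection{The plan}
As in \cite{NPV,BV}, the Fourier transform of the projected natural measure is a lacunary product. Power decay of this product would give positive length \cite{Sh}, but we cannot prove it in a given direction. So we change the measure.

We set aside five sparse classes of digits. The remaining digits still give a projection of dimension $1$. Consider $J$ consecutive scales, which we call levels.

The first class makes the Fourier transform fairly small at all levels but a few resonant ones. Between the resonant levels the projection is then thick: each step removes only a small proportion of it.

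The second class is used to step around the removed gaps. Its digits are chosen according to the point that we want to reach. An $L^p$-improving estimate with $p\approx\log J$ shows that this fails for at most a proportion $J^{-18}$ of the points. All the loss is now confined to $J^{o(1)}$ levels.

The third and fourth classes repeat these two steps with the improved input. This leaves at most $\exp((\log J)^{1/3})$ bad levels. The fifth class then reduces the entropy lost at those levels by a factor $\exp(-(\log J)^{0.6})$. What remains is summable over dyadic $J$.

\section{\bf The Fourier-analytic part}

\subsection{The setup}
Constants, including those in $\lesssim$ and $\approx$, may depend on the maps and on $\theta$. We write $\|x\|$ for the distance from $x$ to $\Z$, and $\hat\mu(\xi)=\int e^{2\pi i\xi x}d\mu(x)$. Random variables that are added together are independent unless we say otherwise.

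We first pass to a common linear part. Fix $1<s_0<\dim_H\G$ and a closed disc $B$ that all the $S_k$ map into itself. For small $r$, a maximal disjoint family of cylinders $S_w(B)$ of diameter $\approx r$ has at least $r^{-s_0}$ members. Their linear parts take $O(\log^L\frac1r)$ values. Keep the words with the most frequent value.

For Theorem \ref{all}, compose these maps on the left with $S_1S_2S_3$, where $S_k$ fixes $z_k$. If the common rotation is a rational multiple of $\pi$, compose also with a map whose rotation is not. For small $r$ we obtain maps $\lambda z+b$, $b\in D$, with disjoint images of $B$, such that
$$
|\lambda|\le\tfrac12,\qquad \arg\lambda\notin\pi\Q,\qquad |\lambda|\cdot\#D>1 .
$$

For Theorems \ref{main} and \ref{quant}, let $d=d'$ be a difference of two distinct elements of $D$. For Theorem \ref{all}, note that
$$
S_1S_2-S_2S_1=(1-\lambda_1)(1-\lambda_2)(z_1-z_2).
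$$
So replacing $S_1S_2S_3$ by $S_2S_1S_3$ or by $S_1S_3S_2$ keeps $\lambda$ and changes the translation by numbers $d$ and $d'$ with $d'/d\notin\Q(\lambda)$.

Multiply the plane by a constant so that the projection becomes a multiple of $\re$. In Theorem \ref{main} this constant can be taken algebraic. Thus, for Theorems \ref{main} and \ref{all} respectively,
\begin{equation}\label{cases}
\text{(I) $d$ is algebraic,}\qquad\text{(II) $d'/d$ is algebraic and not in $\Q(\lambda)$.}
\end{equation}

Translate $D$ so that $0\in D$. Fix $M>5$ with $(1-5/M)\log\#D>\log(1/|\lambda|)$. A position $i\ge1$ has \textbf{class} $k\in\{1,\dots,5\}$ if $i\equiv k\pmod M$, and class $0$ otherwise. In class $0$ put $D_i=D$. In the other classes put $D_i=\{0,d_i\}$, where $d_i=d$ if $\lfloor i/M\rfloor$ is even and $d_i=d'$ if it is odd, and write $a_i=\re(d_i\lambda^i)$. Define the sumsets
$$
X^k(u,v]=\sum_{u<i\le v,\ \operatorname{class}(i)\le k}\re(\lambda^iD_i).
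$$
Then $\proj_\theta\G$ contains a similar copy of the compact set $X^5(0,\infty)$.

Let $r_j$ be the power of $2$ with $|\lambda|^j\le r_j<2|\lambda|^j$. Thus $2\le r_j/r_{j+1}\lesssim1$, and $X^k(u,v]\subset[-Cr_u,Cr_u]$.

\subsection{Entropy}
For a random variable $X$ with density $f$, put
\begin{gather*}
h(X)=-\int f\log f,\qquad \Gamma(W|X)=h(X+W)-h(X),\\
H(a|X)=\int\big(\sqrt{f(x)}-\sqrt{f(x-a)}\big)^2dx.
\end{gather*}
All densities to which this is applied are bounded and have finite variance. The next lemma is proved in Section \ref{standard}.

\begin{lemma}\label{ent}
{\rm(a)} $0\le\Gamma(W|X+W')\le\Gamma(W|X)$. Hence $\Gamma(\sum W_i|X)\le\sum\Gamma(W_i|X)$.

{\rm(b)} If $V$ is integer-valued with rapidly decreasing probabilities, then $\Gamma(aV|X)\le C_VH(a|X)$. If $V$ is a fair bit, then also $\Gamma(aV|X)\ge\frac14H(a|X)$.
\end{lemma}

Let $U_j$ be uniform on $[0,r_j]$. The \textbf{defect} of a random variable $Z$ at level $j$ is
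$$
\delta_j(Z)=h(Z+U_j)-h(Z+U_{j+1}).
$$
In law, $U_j=U_{j+1}+r_{j+1}V$ with $V$ uniform on a bounded set of integers. By Lemma \ref{ent}, if $f$ is the density of $Z+U_{j+1}$, then
\begin{equation}\label{defect}
0\le\delta_j(Z+W)\le\delta_j(Z)\lesssim\|f-f(\cdot-r_{j+1})\|_1\le2 .
\end{equation}
Entropy is at most the logarithm of the length of the support, and $h(Z+U_u)\ge\log r_u$. Therefore
\begin{equation}\label{length}
|\supp Z+[0,r_v]|\ge r_u\exp\Big(-\sum_{u\le j<v}\delta_j(Z)\Big).
\end{equation}
So it suffices to find a random point of $X^5(0,\infty)$ with summable defects.

\subsection{Reduction to one proposition}
Let $\LL_k(n)$ be the least $\LL\ge0$ such that, for every $u\ge0$, the set $X^k(u,u+n]$ has an $r_{u+n}$-separated subset with at least $e^{-\LL}r_u/r_{u+n}$ points.

\begin{lemma}\label{base}
$\LL_0(n)=o(n)$.
\end{lemma}

\begin{proof}
The set $\G_0=\sum_{\operatorname{class}(i)=0}\lambda^iD$ is self-similar with linear part $\lambda^M$, and its dimension exceeds $1$. By \cite{PS}, $\re(\omega\G_0)$ has dimension $1$ whenever $|\omega|=1$. So for all large $n\in M\Z$ it contains $|\lambda|^{-(1-\e)n}$ points at mutual distances greater than $C|\lambda|^n$. The same $n$ works for nearby $\omega$. By compactness, finitely many values of $n$, all as large as we please, serve all $\omega$.

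For $u\in M\Z$ we have $X^0(u,\infty)=\re(\lambda^u\G_0)$. Hence, for one of these $n$, the set $X^0(u,u+n]$ has $|\lambda|^{-(1-\e)n}$ points that are $r_{u+n}$-separated. Such counts multiply over consecutive ranges, with a bounded factor lost at each junction. This gives $\LL_0(n)\le C\e n+C_\e$.
\end{proof}

Let $J$ be a large integer, and put
\begin{equation}\label{param}
m=\lceil C_0\log J\rceil,\qquad\Lambda=\lceil\log^2J\rceil,\qquad\ell_n=3m\Lambda^n,\qquad\ell=\ell_{n_0}.
\end{equation}
Here $C_0$ is a large constant; in particular $m\ge30\log_2J$. The number $n_0$ is the least integer with $p_*:=2\gamma^{n_0}\ge20\log_2J$, where $\gamma>1$ is the constant of Lemma \ref{hyper} below. Thus $\log\ell\lesssim(\log\log J)^2$.

\begin{prop}\label{boot}
Let $k\in\{0,2\}$, and suppose that $\LL_k(n)=o(n)$. For large $J$ put
$$
\kappa=2\LL_k(m)+4\log\ell,\qquad N_k(J)=\exp\big(C\kappa\log(2m/\kappa)\big).
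$$
For every $u\ge0$ there is a random point $Z$ of $X^{k+2}(u,u+J]$ such that $\delta_j(Z)\le J^{-5}$ for all but $N_k(J)$ of the levels $j\in[u,u+J)$.
\end{prop}

By \eqref{defect} and \eqref{length}, the conclusion implies $\LL_{k+2}(J)\lesssim N_k(J)$. For $k=0$ we have $\kappa=o(m)$ by Lemma \ref{base}. Hence $\LL_2(J)\le J^{o(1)}$, which proves Theorem \ref{quant}. For $k=2$ we then have $\kappa=m^{o(1)}$, and so for large $J$
\begin{equation}\label{few}
N_2(J)\le\exp\big((\log J)^{1/3}\big).
\end{equation}

The proof of the proposition has to avoid two kinds of levels. A level $j\ge m$ is \textbf{$\kappa$-resonant} if, for some class $k\ge1$ and some $\xi$ with $1/r_j\le|\xi|\le1/r_{j+1}$,
$$
\prod_{j-m<i\le j,\ \operatorname{class}(i)=k}|\cos\pi\xi a_i|\ge e^{-\kappa}.
$$
A pair of integers $(j,w)$ with $w\ge1$ and $j\ge\Lambda w$ is \textbf{Liouville} if, for some class $k\ge1$ and some $\xi$ with
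\begin{equation}\label{range}
C_1/r_{j-\Lambda w}\le|\xi|\le1/r_{j+w},
\end{equation}
we have $\|\xi a_i\|<c_0$ for all $i\in(j-\Lambda w,j-w]$ of class $k$. The constants $c_0,C_0,C_1$ are fixed in Section \ref{arithsec}, where we prove the following.

\begin{lemma}\label{arith}
Let $J$ be large.

{\rm(a)} If $1\le\kappa\le m$, then at most $\exp(C\kappa\log(2m/\kappa))$ of any $J$ consecutive levels are $\kappa$-resonant.

{\rm(b)} If $(j,w)$ and $(j',w)$ are Liouville and $|j-j'|\le J$, then $|j-j'|\lesssim w$.

{\rm(c)} In either case of \eqref{cases}, no pair with $j\le2J$ is Liouville.
\end{lemma}

Only part (c) uses \eqref{cases}, and it is not needed until Section \ref{last}.

\subsection{Between resonant levels the projection is thick}
Keep the notation of Proposition \ref{boot}. Put $\LL=\LL_k(m)$ and
$$
\eta=e^{2\LL-\kappa}=\ell^{-4}.
$$
For large $J$ we have $\kappa\le m/2$. Suppose that $(u,v]$ has length between $10\ell$ and $J$ and contains no $\kappa$-resonant level. Write $u_n=u+nm$ and $\rho_n=r_{u_n}$.

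\begin{lemma}\label{thick}
There are an interval $I_0$ of length $\rho_2$ and sets $A_n\subset I_0$, defined for $n\ge3$ with $u_{n+1}\le v$, with the following properties.

{\rm(a)} $A_n$ is a union of intervals of length $\gtrsim\rho_n$. For every interval $I$ of length $\min(\rho_{n-3},\rho_2)$ we have $|A_n\cap I|\lesssim\eta|I|$.

{\rm(b)} Every point of $I_0\setminus(A_3\cup\dots\cup A_n)$ is within $\rho_{n-1}$ of $X^{k+1}(u,\infty)$.
\end{lemma}

\begin{proof}
Let $\sigma_n$ be the uniform probability on a largest $\rho_{n+1}$-separated subset of $X^k(u_n,u_{n+1}]$. Let $\nu_n$ be the law of $\sum a_iB_i$, where $i\in(u_n,u_{n+1}]$ has class $k+1$ and the $B_i$ are fair bits. Let $\mu_n$ be the convolution of all $\sigma_{n'}*\nu_{n'}$ with $n'\ge n$. With the Poisson kernel $P_r(x)=r/(\pi(r^2+x^2))$, put
$$
f_n=\mu_0*P_{\rho_n},\qquad\text{so that}\qquad|(\log f_n)'|\le1/\rho_n.
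$$
We claim that, pointwise,
\begin{equation}\label{local}
|f_{n+3}-f_{n+2}|*P_{\rho_n}\lesssim\eta f_n\qquad(n\ge0,\ u_{n+4}\le v).
\end{equation}

Let $\Delta=\mu_n*(P_{\rho_{n+3}}-P_{\rho_{n+2}})$ and $\sigma=\sigma_n*\sigma_{n+1}*\sigma_{n+2}$. Then
$$
|\hat\Delta(\xi)|\lesssim e^{-\kappa}|\hat\sigma(\xi)|e^{-\pi\rho_{n+3}|\xi|}.
$$
Indeed, for $|\xi|\le1/\rho_{n+1}$ the transforms of the two kernels differ by $O(2^{-m})$. For $1/\rho_{n+1}\le|\xi|\le1/\rho_{n+4}$ we use the absence of resonant levels. For larger $|\xi|$ the kernels supply an extra factor $\exp(-2^m)$.

An interval of length $\rho_{n+3}$ contains the sums of $O(1)$ triples of atoms of $\sigma_n,\sigma_{n+1},\sigma_{n+2}$. Hence $\sigma*P_{\rho_{n+3}/2}\lesssim e^{3\LL}/\rho_n$, and Plancherel's theorem gives $\|\Delta\|_2\lesssim\eta\rho_n^{-1/2}$.

So the integral of $|\Delta|$ over $[-C\rho_n,C\rho_n]$ is $O(\eta)$. Outside this interval, $|\Delta|\lesssim2^{-2m}P_{\rho_n}$. It follows that
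$$
|\Delta|*P_{\rho_n}\lesssim\eta P_{\rho_n}\lesssim\eta\,\mu_n*P_{\rho_n}.
$$
Convolving with the earlier factors of $\mu_0$ proves \eqref{local}.

In particular $\int(|f_3-f_2|+|f_4-f_3|)\lesssim\eta\int f_2$. Choose an interval $I_0$ of length $\rho_2$ over which the same inequality holds. For $n\ge3$, take the points of $I_0$ at which $n$ is the first index $\ge3$ with $f_n<f_{n-1}/2$. Let $A_n$ be their $c\rho_n$-neighborhood in $I_0$. If $c$ is small, the bound on the logarithmic derivatives gives
$$
f_{n-1}-f_n\gtrsim f_{n-1}\gtrsim f_{\max(n-3,2)}\quad\text{on }A_n.
$$
Now (a) follows from \eqref{local} when $n\ge5$, and from the choice of $I_0$ when $n=3,4$.

At a point as in (b) we have $f_n\ge f_{n-1}/2$. Since $P_{\rho_n}(x)\le2^{1-m}P_{\rho_{n-1}}(x)$ for $|x|\ge\rho_{n-1}$, this point is within $\rho_{n-1}$ of $\supp\mu_0$.
\end{proof}

\section{\bf Combinatorial part: stepping around the gaps}

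The gaps $A_n$ may cover almost all of $I_0$ after about $1/\eta$ steps, which is far fewer than $J$. We use class $k+2$ to avoid them. Put
$$
\|f\|_{p,u}=\sup_{|I|=r_u}\Big(\frac1{|I|}\int_I|f|^p\Big)^{1/p}.
$$
This norm does not increase when $u$ decreases, or when $f$ is convolved with a probability measure. The next lemma is proved in Section \ref{standard}.

\begin{lemma}\label{hyper}
There is $\gamma>1$, independent of $J$, with the following property. Suppose that $(j,w)$ is not Liouville. Let $\nu$ be the law of $\sum a_iB_i$ over the positions $i\in(j-\Lambda w,j-w]$ of one nonzero class, where the $B_i$ are bits with mean $\frac1{10}$. Let $p\ge2$, and let $f>0$ be bounded with $|(\log f)'|\le1/(p\,r_{j+w})$. Then
$$
\|f*\nu\|_{\gamma p,\,j-\Lambda w}\le C^{1/p}\|f\|_{p,\,j-\Lambda w}.
$$
\end{lemma}

Call $j$ \textbf{exceptional} if it is $\kappa$-resonant, or if $(j,\ell_n)$ is Liouville for some $n<n_0$.

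\begin{lemma}\label{dodge}
Suppose that $(u,v]$ has length between $10\ell$ and $J$ and contains no exceptional level. Then there is an interval $I$ with $|I|\ge r_{u+3\ell}$ such that all but a proportion $J^{-18}$ of $I$ lies within $Cr_{v-2\ell}$ of $X^{k+2}(u,v]$.
\end{lemma}

\begin{proof}
Take $I_0=[x_0,x_0+\rho_2]$ and the sets $A_n$ from Lemma \ref{thick}. Put $v_s=u_2+s\ell$, and let $s_*$ be the largest $s$ with $v_s\le v-m$.

Write a uniform point of $I_0$ as $x=x_0+x_1+x_2+\cdots$, where $x_s$ is uniform on $r_{v_s}\Z\cap[0,r_{v_{s-1}})$. Put $y_1=0$. For $s\ge2$ put $y_s=\sum a_iB_i$, where $i\in(v_{s-1},v_s]$ has class $k+2$ and the bits have mean $\frac1{10}$. Let
$$
z_s=x_0+\sum_{1\le s'\le s}(x_{s'}-y_{s'}).
$$
Fix $C_2$ such that $|z_{s'}-z_s|<C_2r_{v_s}$ whenever $s'>s$.

For $s\le s_*$, let $E_s$ be the event that $z_s$ is within $C_2r_{v_s}$ of some $A_n$ with $v_{s-1}<u_n\le v_s$. Include in $E_1$ the event that $z_1$ is this close to an endpoint of $I_0$. Let $E_s$ be empty for $s>s_*$. If no $E_s$ occurs, then Lemma \ref{thick}(b) applies to $z_{s_*}$ with $u_n=v_{s_*}$. In that case $x$ is within $Cr_{v-2\ell}$ of $X^{k+2}(u,v]$.

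\smallskip
\emph{Step 1: independent digits.} Let $\varphi_n=1_{A_n}*P_{\rho_n}$, ignoring empty $A_n$. Then $\varphi_n\le1$ and $|(\log\varphi_n)'|\le1/\rho_n$. Also $\varphi_n\gtrsim1$ within distance $C_2\rho_n$ of $A_n$. By Lemma \ref{thick}(a),
\begin{equation}\label{start}
\PP(E_1)+\PP(E_2)\lesssim\ell\eta+2^{-\ell}=o(1).
\end{equation}

Let $s\ge3$ and $j=u_n\in(v_{s-1},v_s]$. We start from $\|\varphi_n\|_{2,j-\ell_0}\lesssim\eta^{1/2}$ and apply Lemma \ref{hyper} with $w=\ell_0,\ell_1,\dots,\ell_{n_0-1}$ in turn. The blocks of digits used are disjoint and lie in $(v_{s-2},v_s]$. The condition on the derivative holds because $p_*\le2^{m}$. The constants $C^{1/p}$ have a bounded product. So if $\nu$ is the law of $y_{s-1}+y_s$, then
$$
\Big\|\sum_{v_{s-1}<u_n\le v_s}\varphi_n*\nu\Big\|_{p_*,\,v_{s-2}}\lesssim\ell\eta^{1/2}=1/\ell.
$$

Define
$$
\pi_s=\PP(E_s\mid x_1,\dots,x_s,\ y_1,\dots,y_{s-2}).
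$$
Up to a constant, $\pi_s$ is bounded by the sum inside the norm, evaluated at $z_{s-2}+x_{s-1}+x_s$. The variable $x_{s-1}+x_s$ is uniform on a grid of step $r_{v_s}$ in an interval of length $r_{v_{s-2}}$. The sum varies by a bounded factor over one step of this grid. Hence, for any fixed values of the variables of index at most $s-2$, Chebyshev's inequality gives
\begin{equation}\label{tail}
\PP(\pi_s>\tfrac1{16})\le(C/\ell)^{p_*}\le J^{-20}.
\end{equation}

\smallskip
\emph{Step 2: digits chosen according to $x$.} Call a string $(x_1,\dots,x_s;y_1,\dots,y_{s-1})$ safe if none of $E_1,\dots,E_{s-1}$ occurs and the values of $y_s$ that produce $E_s$ have probability at most $\frac14$. By \eqref{start}, the string $(x_1,x_2;0)$ is safe with probability at least $\frac12$.

Given a safe string with $s\ge2$, reveal $x_{s+1}$. If $\pi_{s+1}>\frac1{16}$, give up. Otherwise, by Markov's inequality, the values of $y_s$ that make the next string safe have probability at least $\frac12$. Draw $y_s$ from its law conditioned on this set, and continue.

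The choices of $y_1,\dots,y_{s-2}$ use only $x_1,\dots,x_{s-1}$. Given all these, $x_s$ and $x_{s+1}$ are still independent and uniform. The probability of each value of $y_{s-1}$ is at most doubled. So by \eqref{tail}, the probability that we give up at step $s$ is at most $2J^{-20}$.

At most $J$ steps matter. Hence for some safe $(x_1,x_2;0)$ the conditional probability of ever giving up is at most $4J^{-19}$. Take $I=x_0+x_1+x_2+[0,r_{v_2}]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{boot}]
By Lemma \ref{arith}(a) and (b), the given range contains at most $\exp(C\kappa\log(2m/\kappa))+C\ell$ exceptional levels. They cut it into stretches. Let $(u',v']$ be one of length at least $10\ell$.

Choose $x$ uniformly in the good part of the interval $I$ from Lemma \ref{dodge}. Let $Z'$ be a nearest point of $X^{k+2}(u',v']$. Suppose that $u'+4\ell\le j<v'-3\ell$. The density of $Z'+U_{j+1}$ is within $O(J^{-18}+2^{-\ell})$, in $L^1$, of the uniform density on $I$. A shift by $r_{j+1}$ changes the latter by $O(2^{-\ell})$. So \eqref{defect} gives $\delta_j(Z')\le J^{-5}$.

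Let $Z$ be the sum of the variables $Z'$ over all these stretches. By \eqref{defect}, $\delta_j(Z)\le J^{-5}$ unless $j$ is within $10\ell$ of an exceptional level or of an end of the range. Since $\ell\le e^{\kappa}$, there are at most $N_k(J)$ such levels.
\end{proof}

\section{\bf Removing the remaining levels}\label{last}

In this section we prove Theorems \ref{main} and \ref{all}. Apply Proposition \ref{boot} with $k=2$ to $(J,2J]$ for every large dyadic $J$. Let $Z\in X^4(0,\infty)$ be the sum of the resulting variables. Let $Y=\sum a_iB_i$, over all positions of class $5$, with fair bits. We show that
\begin{equation}\label{goal}
\sum_{J\le j<2J}\delta_j(Z+Y)\le\exp\big(-(\log J)^{1/2}\big)
\end{equation}
for large dyadic $J$. This bound is summable. By \eqref{length} and compactness it gives $|X^5(0,\infty)|>0$, which proves both theorems.

Fix $J$. By \eqref{few}, we have $\delta_j(Z)\lesssim J^{-5}$ on $[J/2,2J)$ outside a set $\mathcal N$ of at most $N=2\exp((\log J)^{1/3})$ levels. Choose $u\in[J/2,J]$ such that $[u,u+2\sqrt J]$ misses $\mathcal N$. Let $\mathcal I$ be the set of positions of class $5$ in $(u+\sqrt J,2J]$. For $T\subset\mathcal I$ put
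\begin{gather*}
Z_T=Z+\sum_{i\in T}a_iB_i,\qquad g_i(T)=\Gamma(a_iB\,|\,Z_T+U_{2J}),\\
\DD(T)=\sum_{u\le j<2J}\delta_j(Z_T)=h(Z_T+U_u)-h(Z_T+U_{2J}),
\end{gather*}
where $B$ is a new fair bit.

\begin{lemma}\label{lsi}
If $\DD(T)\ge J^{-2}$, then $\sum_{i\in\mathcal I}g_i(T)\ge(\log J)^{0.6}\,\DD(T)$.
\end{lemma}

\begin{proof}
Write $\DD=\DD(T)$ and $g_i=g_i(T)$. Let $\omega$ be the measure that gives mass $\delta_j(Z_T)$ to each $j\in[u,2J)$ with $\delta_j(Z_T)\ge\DD/4N$. By \eqref{defect}, its atoms lie in $\mathcal N$, and its total mass is between $\DD/2$ and $\DD$.

Put $w_n=m(4\Lambda)^n$ for $0\le n\le n_1$, where $n_1$ is the largest index with $w_{n_1}\le\sqrt J$. Thus $n_1\approx\log J/\log\log J$. Write
$$
\omega_n(j)=\omega([j-w_n/2,\,j+w_n/2]),\qquad\Pi_n(j)=\mathcal I\cap(j-\Lambda w_n,\,j-w_n].
$$
We claim that, for every atom $j$ and every $n<n_1$,
\begin{equation}\label{hall}
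\omega_n(j)\lesssim\sum_{i\in\Pi_n(j)}g_i.
\end{equation}

Let $w=w_n$. By Lemma \ref{arith}(c), the pair $(j,w)$ is not Liouville. By the choice of $u$, the set $\Pi_n(j)$ contains all positions of class $5$ in $(j-\Lambda w,j-w]$. Lemma \ref{kill} below gives a random variable $W$ whose characteristic function vanishes on the range \eqref{range}. By that lemma and Lemma \ref{ent}(b),
$$
\Gamma(W|Z_T+U_{2J})\lesssim\sum_{i\in\Pi_n(j)}g_i.
$$

Let $K$ be a Schwartz function with $\hat K=1$ on $[-\frac12,\frac12]$ and $\supp\hat K\subset[-1,1]$. Put $K_r=r^{-1}K(\cdot/r)$. If $|j'-j|\le w/2$ and $f$ is the density of $W+U_{j'+1}$, then
$$
f*K_{r_{j+w}}=f*K_{r_{j-w}}.
$$
The left side is within $O(2^{-w/2})$ of $f$ in $L^1$. The right side changes by $O(2^{-w/2})$ in $L^1$ under a shift by $r_{j'+1}$. By \eqref{defect}, $\delta_{j'}(Z_T+W)\lesssim2^{-w/2}$.

Let $[a,b)$ be the range of integers $j'<2J$ with $|j'-j|\le w/2$. Lemma \ref{ent}(a) gives
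\begin{align*}
\omega_n(j)&\le h(Z_T+U_a)-h(Z_T+U_b)\\
&\le\sum_{a\le j'<b}\delta_{j'}(Z_T+W)+\Gamma(W|Z_T+U_b)
\lesssim J^{-10}+\sum_{i\in\Pi_n(j)}g_i .
\end{align*}
Since $\omega_n(j)\ge\DD/4N\ge J^{-3}$, this proves \eqref{hall}.

Call $(j,n)$ good if $j$ is an atom, $n<n_1$ and $\omega_{n+1}(j)\le2\omega_n(j)$. For each atom, at most $\log_24N\le n_1/2$ values of $n$ are not good. If $(j,n)$ is good and $i\in\Pi_n(j)$, then the closed interval $I_{ij}$ with center $i$ and radius $|j-i|$ lies within $w_{n+1}/2$ of $j$. So $\omega(I_{ij})\le2\omega_n(j)$. For fixed $j$ the sets $\Pi_n(j)$ are disjoint. Therefore \eqref{hall} gives
$$
n_1\DD\lesssim\sum_{(j,n)\ \mathrm{good}}\omega(\{j\})
\lesssim\sum_{(j,n)\ \mathrm{good}}\frac{\omega(\{j\})}{\omega_n(j)}\sum_{i\in\Pi_n(j)}g_i
\lesssim\sum_{i\in\mathcal I}g_i\sum_{j}\frac{\omega(\{j\})}{\omega(I_{ij})}.
$$
Ordering the atoms by their distance from $i$ shows that the inner sum is at most $1+\log4N$. Finally, $n_1/\log4N\gtrsim(\log J)^{2/3}/\log\log J$.
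\end{proof}

Now let $T$ contain each element of $\mathcal I$ independently with probability $t$, and put $F(t)=\EE\,\DD(T)$. Then $F(0)\lesssim N$, and
$$
-F'(t)=\sum_{i\in\mathcal I}\EE\big[\DD(T\setminus\{i\})-\DD(T\cup\{i\})\big].
$$
The bracket equals $g_i(T\setminus\{i\})-\Gamma(a_iB\,|\,Z_{T\setminus\{i\}}+U_u)$. By Lemma \ref{ent}, the first term is at least $g_i(T)$. The second is at most $\Gamma(a_iB|U_u)\lesssim2^{-\sqrt J}$. Lemma \ref{lsi} now yields
$$
-F'(t)\ge(\log J)^{0.6}\big(F(t)-2J^{-2}\big).
$$
Hence $F(1)\lesssim N\exp(-(\log J)^{0.6})+J^{-2}$. By \eqref{defect}, the left side of \eqref{goal} is at most $F(1)$. This proves \eqref{goal}. It remains to prove the lemmas that we have postponed.

\section{\bf Counting the exceptional levels}\label{arithsec}

Here we prove Lemma \ref{arith}. Let $\operatorname{ht}$ be the logarithmic Weil height, and put $\tau=\lambda/\bar\lambda$. This algebraic number is not a root of unity, so $\operatorname{ht}(\tau)>0$. We use the following case of Baker's theorem \cite{BW}. If $\alpha\ne0$ lies in a fixed number field, $n\in\Z$ and $\alpha\tau^n\ne1$, then
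\begin{equation}\label{baker}
|\alpha\tau^n-1|\ge\exp\big(-C(1+\operatorname{ht}(\alpha))\log(2+|n|)\big).
\end{equation}
If instead $\alpha\tau^n=1$, then $|n|\lesssim\operatorname{ht}(\alpha)$.

Let $\Theta=\lambda^{-2M}$. It is not real, and $|\Theta|>1$. Let $R\in\Z[x]$ be its minimal polynomial, of degree $e$. Take $c_0$ smaller than the reciprocal of the sum of the absolute values of the coefficients of $R$.

In a given block and class, let $i_0$ be the last position with $\lfloor i_0/M\rfloor$ even. For real $\xi\neq0$ put $\zeta=\xi d\lambda^{i_0}$. Then
\begin{equation}\label{zeta}
\xi a_{i_0-2Mn}=\re(\zeta\Theta^n),\qquad\zeta/\bar\zeta=(d/\bar d)\,\tau^{i_0}.
\end{equation}
Let $K_n$ be an integer nearest to $\re(\zeta\Theta^n)$. The numbers $\re(\zeta\Theta^n)$ satisfy the linear recurrence with characteristic polynomial $R$. So $K_n,\dots,K_{n+e-1}$ leave $O(1)$ possibilities for $K_{n+e}$. If all $e+1$ rounding errors are less than $c_0$, then these integers satisfy the recurrence exactly, and $K_{n+e}$ is determined.

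\subsection{Resonant levels}
Let $j$ be $\kappa$-resonant, with block $(j-m,j]$, and put $n_2=\lfloor m/2M\rfloor-1$. Here $|\zeta|\approx1$. All but $O(\kappa)$ of the rounding errors for $0\le n\le n_2$ are less than $c_0$. So $(K_0,\dots,K_{n_2})$ belongs to a list of at most $\exp(C\kappa\log(2m/\kappa))$ sequences, and the list does not depend on $j$.

Since $\Theta$ is not real, the last two terms determine $\zeta$ up to $O(|\Theta|^{-n_2})$. Suppose that two resonant levels at distance at most $J$ give the same sequence. By \eqref{zeta},
$$
|\tau^{i_0-i_0'}-1|\lesssim|\Theta|^{-n_2}.
$$
If $C_0$ is large, \eqref{baker} forces $i_0=i_0'$. So each sequence occurs for $O(1)$ levels, and (a) follows.

\subsection{Liouville pairs}
Let $(j,w)$ be Liouville, with block $(j-\Lambda w,j-w]$. Now all rounding errors for $0\le n\le n_3$ are less than $c_0$, where $n_3\approx\Lambda w$ indexes the first relevant position of the block. By \eqref{range}, $|\zeta|\le e^{Cw}$. If $C_1$ is large, then also $|\zeta\Theta^{n_3}|\ge1$.

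First, $|\zeta\Theta|>\frac12$. Otherwise choose $n\ge0$ with $|\zeta\Theta^{n+1}|\le\frac12<|\zeta\Theta^{n+2}|$. Since $\Theta$ is not real, one of $\re(\zeta\Theta^n)$ and $\re(\zeta\Theta^{n+1})$ has modulus between $c(\Theta)>0$ and $\frac12$. This is impossible if we take $c_0<c(\Theta)$.

Write $R(x)/(x-\Theta)=\sum_{t<e}q_tx^t$, and put
$$
\beta=\frac2{R'(\Theta)}\sum_{t<e}q_tK_t\in\Q(\Theta).
$$
Then $\operatorname{ht}(\beta)\lesssim w$. By the recurrence, replacing $K_t$ by $K_{n+t}$ in this formula gives $\beta\Theta^n$, for $n\le n_3-e$. Replacing $K_t$ by $\re(\zeta\Theta^{n+t})$ gives $\zeta\Theta^n$, because $\bar\Theta$ is a root of $R(x)/(x-\Theta)$. Taking $n=n_3-e$, we get
\begin{equation}\label{approx}
|\zeta/\beta-1|\lesssim e^{-c\Lambda w}.
\end{equation}

For (b), apply \eqref{zeta} and \eqref{approx} to both pairs. We get $|\alpha\tau^{i_0-i_0'}-1|\lesssim e^{-c\Lambda w}$, with $\alpha\in\Q(\Theta,\bar\Theta)$ and $\operatorname{ht}(\alpha)\lesssim w$. Since $\Lambda\ge\log^2J$, \eqref{baker} forces $\alpha\tau^{i_0-i_0'}=1$. Hence $|j-j'|\lesssim w$.

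For (c) in case (I), we get $|\alpha\tau^{i_0}-1|\lesssim e^{-c\Lambda w}$ with $\alpha=d\bar\beta/(\bar d\beta)$. The same argument gives $i_0\lesssim w$, which contradicts $j\ge\Lambda w$.

In case (II), apply the proof of \eqref{approx} also to the positions with $\lfloor i/M\rfloor$ odd. This gives a second number $\beta'\in\Q(\Theta)$ of height $O(w)$, with
$$
\big|(d'/d)\lambda^{\pm M}\beta/\beta'-1\big|\lesssim e^{-c\Lambda w}.
$$
The number inside the absolute value is not zero, because $d'/d\notin\Q(\lambda)$. It lies in a fixed number field and has height $O(w)$. By Liouville's inequality its modulus is at least $e^{-Cw}$, a contradiction. \qed

\section{\bf Lemmas on entropy and hypercontractivity}\label{standard}

\subsection{Proof of Lemma \ref{ent}}
The quantity $\Gamma(W|X)$ is the mutual information of $W$ and $X+W$. It is nonnegative, and it cannot increase when independent noise is added to $X+W$. This is (a), the inequality of Kaimanovich and Vershik \cite{KV}.

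For (b), let $p_n=\PP(V=n)$, $f_n=f(\cdot-na)$ and $\bar f=\sum p_nf_n$. Then
$$
\Gamma(aV|X)=\sum_n p_n\int f_n\log(f_n/\bar f).
$$
We use the elementary bounds
$$
(\sqrt t-1)^2\le t\log t-t+1\le C(1+\log^+t)(\sqrt t-1)^2.
$$
We have $f_n/\bar f\le1/p_n$. By convexity and the triangle inequality in $L^2$,
$$
\big\|\sqrt{f_n}-\sqrt{\bar f}\big\|_2^2\le\sum_{n'}p_{n'}(n-n')^2H(a|X).
$$
The upper estimate follows, since $\sum p_np_{n'}(n-n')^2(1+\log\frac1{p_n})<\infty$. For a fair bit, the lower elementary bound and the triangle inequality give $\Gamma(aV|X)\ge\frac14H(a|X)$. \qed

\subsection{A random variable with a spectral gap}

\begin{lemma}\label{kill}
Suppose that $(j,w)$ is not Liouville. Let $\Pi$ be the set of positions of one nonzero class in $(j-\Lambda w,j-w]$. There is a random variable $W$ whose characteristic function vanishes on \eqref{range}, and which satisfies, for every $X$,
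$$
\Gamma(W|X)\lesssim\sum_{i\in\Pi}H(a_i|X).
$$
\end{lemma}

\begin{proof}
Fix a smooth function $\psi$ on $\R/\Z$, supported in $\{\|x\|<c_0/2\}$, with $\|\psi\|_2=1$. Let the $V_i$ be independent with $\PP(V_i=n)=|\hat\psi(n)|^2$. The characteristic function of $V_i$ is the autocorrelation of $\psi$, so it vanishes where $\|x\|\ge c_0$. Take $W=\sum_{i\in\Pi}a_iV_i$ and apply Lemma \ref{ent}.
\end{proof}

\subsection{Proof of Lemma \ref{hyper}}
Rescale the line so that $r_{j-\Lambda w}=1$, and write $r$ for the rescaled $r_{j+w}$. Let $\Pi$ and $W$ be as in Lemma \ref{kill}. We first prove a logarithmic Sobolev inequality. If the density $\varrho$ of $X$ satisfies $|(\log\varrho)'|\le3/r$, then
\begin{equation}\label{LS}
-h(X)\le C+C\sum_{i\in\Pi}H(a_i|X).
\end{equation}

Let $W'$ be $r$ times a fixed random variable whose density is a Schwartz function with spectrum in $[-1,1]$. Then
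$$
h(X+W')\le-\EE\log\varrho(X+W')\le h(X)+C.
$$
The density of $W+W'$ has spectrum in $[-C_1,C_1]$, so it is at most $2C_1$. Therefore
$$
-C\le h(W+W')\le h(X+W+W')\le h(X+W')+\Gamma(W|X),
$$
and \eqref{LS} follows.

Next let $g>0$ decay exponentially and satisfy $|(\log g)'|\le1/r$. For $0\le t\le\frac1{10}$, let $\nu_t$ be the law of $\sum_{i\in\Pi}a_iB_i$ with bits of mean $t$. Put $F=g*\nu_t$ and $q=2+\e t$, with $\e\in(0,1)$ to be chosen. Let $X$ have density $F^q/\int F^q$. Then
\begin{equation}\label{gross}
\frac d{dt}\log\|F\|_q=-\frac{\e}{q^2}\,h(X)+\frac{\int F^{q-1}\partial_tF}{\int F^q}.
\end{equation}

Let $T_i$ be translation by $a_i$. Write $F=(1-t)G_i+tT_iG_i$, where $G_i$ is the convolution with the $i$-th factor omitted. Then $\partial_tF=\sum_i(T_iG_i-G_i)$. For $x,y\ge0$ we have
\begin{equation}\label{two}
\big((1-t)x+ty\big)^{q-1}(y-x)\le\frac{y^q-x^q}q-c\,(x^{q/2}-y^{q/2})^2.
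\end{equation}
To see this, note that $(y^q-x^q)/(q(y-x))$ is the mean of the convex function $z^{q-1}$ between $x$ and $y$. If $y>x$, bound this mean below by the value at the midpoint. If $y<x$, bound it above by $(x^{q-1}+y^{q-1})/2$. Since $t\le\frac1{10}$ and $2\le q\le3$, in both cases the gain is at least $c\max(x,y)^{q-2}(x-y)^2$.

Integrate \eqref{two} with $x=G_i$ and $y=T_iG_i$. Since $F$ lies between $G_i$ and $T_iG_i$,
$$
\int F^{q-1}(T_iG_i-G_i)\le-c\,\|G_i^{q/2}-T_iG_i^{q/2}\|_2^2\le-\frac c4\,\|F^{q/2}-T_iF^{q/2}\|_2^2 .
$$
So the last term of \eqref{gross} is at most $-\frac c4\sum_iH(a_i|X)$. If $\e$ is a small constant, \eqref{LS} shows that the derivative in \eqref{gross} is at most $C$. Hence
$$
\|g*\nu\|_{2\gamma}\lesssim\|g\|_2,\qquad\gamma=1+\e/20.
$$

Apply this to $g(x)=f(x)^{p/2}e^{-|x-x_0|}$, for arbitrary $x_0$. The measure $\nu$ is supported in $[-C,C]$, and $(f*\nu)^{p/2}\le f^{p/2}*\nu$ by Jensen's inequality. We obtain
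$$
\|f*\nu\|_{\gamma p,\,j-\Lambda w}^{p/2}\lesssim\|f\|_{p,\,j-\Lambda w}^{p/2},
$$
which is the lemma. \qed

\section{\bf Discussion}\label{discussion}

\subsection{Null directions exist}
The following example adapts the constructions of singular measures in \cite{NPS,R1}. Let $\beta$ be a high power of $2+i$. Let $\G$ consist of the sums $\sum_{k\ge1}b_k\beta^{-k}$, where the $b_k$ are Gaussian integers with both coordinates in $[0,|\beta|^{0.6}]$. Then $\G$ lies in the disc $|z|\le\frac1{10}$, its pieces are disjoint, and $\dim_H\G\ge1.2$.

For every $n$ we have $\re(\beta^n\G)\subset\Z+[-\frac1{10},\frac1{10}]$. Suppose that $|\omega|=1$ and that $\big|\,|\beta|^n\omega-\beta^n\big|<1$ for infinitely many $n$. For these $n$,
$$
|\beta|^n\re(\omega\G)\subset\Z+[-\tfrac15,\tfrac15].
$$
So $\re(\omega\G)$ has no density point and is null. Such $\omega$ form a dense $G_\delta$ subset of the circle. By Theorem \ref{main}, all their slopes are transcendental. The fixed points here lie in $\Q(i)$, as Theorem \ref{all} requires.

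\subsection{What is not proved}
We get positive length, and not an interval. The exponent supplied by Lemma \ref{hyper} is much smaller than the number of levels it uses, so we cannot pass from \eqref{tail} to a statement about every point.

The irrational rotation is used in Lemma \ref{arith}(a). It changes the direction from one level to the next, so that one resonance cannot recur soon. For the rotation-free sets of \cite{BV} a single resonance can recur at every level, and our argument does not apply.

Finally, setting digits aside costs a little dimension. The method therefore says nothing about the decay of Favard length at dimension exactly one.

\begin{thebibliography}{NPV}

\bibitem[ARW]{ARW} A. Algom, F. Rodriguez Hertz, Z. Wang, \emph{Absolutely continuous convolutions and projections of fractal measures}, arXiv:2609.36035.

\bibitem[BW]{BW} A. Baker, G. W\"ustholz, \emph{Logarithmic forms and group varieties}, J. Reine Angew. Math. 442 (1993).

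\bibitem[BV]{BV} M. Bond, A. Volberg, \emph{Buffon's needle landing near Besicovitch irregular self-similar sets}, arXiv preprint, 2009.

\bibitem[Ch]{Ch} M. Christ, \emph{A convolution inequality concerning Cantor--Lebesgue measures}, Rev. Mat. Iberoamericana 1 (1985).

\bibitem[Gr]{Gr} L. Gross, \emph{Logarithmic Sobolev inequalities}, Amer. J. Math. 97 (1975).

\bibitem[JS]{JS} X. Jin, T. Sahlsten, \emph{Diophantine conditions for absolute continuity of projections for self-similar measures}, arXiv:2611.12607.

\bibitem[KV]{KV} V. Kaimanovich, A. Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. 11 (1983).

\bibitem[Ke]{Ke} R. Kenyon, \emph{Projecting the one-dimensional Sierpinski gasket}, Israel J. Math. 97 (1997).

\bibitem[Ma]{Ma} J. Marstrand, \emph{Some fundamental geometrical properties of plane sets of fractional dimensions}, Proc. London Math. Soc. 4 (1954).

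\bibitem[NPS]{NPS} F. Nazarov, Y. Peres, P. Shmerkin, \emph{Convolutions of Cantor measures without resonance}, Israel J. Math. 187 (2012).

\bibitem[NPV]{NPV} F. Nazarov, Y. Peres, A. Volberg, \emph{The power law for the Buffon needle probability of the four-corner Cantor set}, St. Petersburg Math. J. 22 (2011).

\bibitem[PSS]{PSS} Y. Peres, W. Schlag, B. Solomyak, \emph{Sixty years of Bernoulli convolutions}, in Fractal Geometry and Stochastics II, Birkh\"auser, 2000.

\bibitem[PS]{PS} Y. Peres, P. Shmerkin, \emph{Resonance between Cantor sets}, Ergodic Theory Dynam. Systems 29 (2009).

\bibitem[R1]{R1} A. Rapaport, \emph{A self-similar measure with dense rotations, singular projections and discrete slices}, Adv. Math. 321 (2017).

\bibitem[R2]{R2} A. Rapaport, \emph{On self-similar measures with absolutely continuous projections and dimension conservation in each direction}, Ergodic Theory Dynam. Systems 40 (2020).

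\bibitem[Sh]{Sh} P. Shmerkin, \emph{On the exceptional set for absolute continuity of Bernoulli convolutions}, Geom. Funct. Anal. 24 (2014).

\bibitem[SS]{SS} P. Shmerkin, B. Solomyak, \emph{Absolute continuity of self-similar measures, their projections and convolutions}, Trans. Amer. Math. Soc. 368 (2016).

\bibitem[St]{St} C. Stewart, \emph{On the representation of an integer in two different bases}, J. Reine Angew. Math. 319 (1980).

\end{thebibliography}
\end{document}
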